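\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{citedtheorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Spherical maximal functions with arbitrary radii]{The off-diagonal estimates for local spherical maximal functions with arbitrary sets of radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $d\ge2$ and let $E\subset[1,2]$ be arbitrary. For every pair $p<q$ we give a necessary and sufficient condition, in terms of covering numbers of $E$, for $\sup_{t\in E}|f*d\sigma_t|$ to be bounded from $L^p(\R^d)$ to $L^q(\R^d)$. No endpoint is excluded. For $E=[1,2]$ this contains the recent endpoint theorem of Lee and Zhao, which we also sharpen to the optimal range of Lorentz spaces. We show that the corresponding statement for $p=q$, conjectured by Roos and Seeger, is false in the plane.
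\end{abstract}
\maketitle

\section{Introduction}

Let $A_tf(x)$ be the mean of $f$ over the sphere of radius $t$ centered at $x\in\R^d$, $d\ge2$. For a nonempty set $E\subset[1,2]$ put
\[
 \M_Ef(x)=\sup_{t\in E}|A_tf(x)|,\qquad \M=\M_{[1,2]}.
\]
This paper is concerned with the inequality
\begin{equation}\label{eq:bound}
 \|\M_Ef\|_{L^q(\R^d)}\le C\|f\|_{L^p(\R^d)}.
\end{equation}

For the full interval the problem has just been settled. Let $p_d=\frac{d^2+1}{d(d-1)}$ and $q_d=\frac{d^2+1}{d-1}$, and let $\mathcal H_d$ be the closed polygon with vertices
\[
 P_1=(0,0),\quad P_2=(\tfrac{d-1}d,\tfrac{d-1}d),\quad
 P_3=(\tfrac{d-1}d,\tfrac1d),\quad P_4=(\tfrac1{p_d},\tfrac1{q_d}).
\]
By the work of Stein \cite{Stein}, Bourgain \cite{B86}, Schlag \cite{Schlag}, Schlag--Sogge \cite{SS} and Lee \cite{Lee},
\begin{equation}\label{eq:known}
 \M:L^p\to L^q\quad\text{if }(1/p,1/q)\in\mathcal H_d\setminus([P_2,P_3]\cup\{P_4\}),
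\end{equation}
and boundedness fails on $[P_2,P_3]$ and outside $\mathcal H_d$. Lee--Zhao \cite{LZ} proved the strong type bound at the last point $P_4$.

For general $E$, the known results are stated in terms of the least number $N(E,\delta)$ of intervals of length $\delta$ that cover $E$. Anderson--Hughes--Roos--Seeger \cite{AHRS} and Roos--Seeger \cite{RS} proved \eqref{eq:bound} inside a quadrangle determined by the Minkowski and Assouad dimensions of $E$. This region is sharp for some sets but not for all. Its off-diagonal vertices have the form
\[
 Q_3(\beta)=\big(\tfrac{d-\beta}{d-\beta+1},\tfrac1{d-\beta+1}\big),\qquad
 Q_4(\gamma)=\big(\tfrac{d(d-1)}{d^2+2\gamma-1},\tfrac{d-1}{d^2+2\gamma-1}\big).
\]
Restricted weak type estimates at these points are due to \cite{AHRS} and Lee--Roncal--Zhang--Zhao \cite{LRZZ}.

Our main result decides \eqref{eq:bound} for every $E$ and every $p\ne q$. Already a single average is unbounded if $q<p$, $p=1<q$ or $p<q=\infty$, so we assume $1<p<q<\infty$. Throughout the paper
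\[
 a=d-\frac qp,\qquad b=\frac{d-1}2\Big(\frac q{p'}-1\Big).
\]

\begin{theorem}\label{thm:main}
Let $d\ge2$, $1<p<q<\infty$, and let $E\subset[1,2]$ be nonempty. Then \eqref{eq:bound} holds if and only if, uniformly for $0<\delta<1$ and intervals $I$ with $|I|\ge\delta$,
\begin{align}
 N(E\cap I,\delta)&\lesssim\delta^{-a}(|I|/\delta)^b
   &&\text{when }q>p',\label{eq:C1}\\
 N(E,\delta)&\lesssim\delta^{-a-2b}
   &&\text{when }q\le p',\ p\ne\tfrac d{d-1},\label{eq:C2}\\
 N(E,\delta)&\lesssim\delta^{-1}(\log\tfrac2\delta)^{-q/d}
   &&\text{when }q\le p',\ p=\tfrac d{d-1}.\label{eq:C3}
\end{align}
\end{theorem}

The point $Q_3(\beta)$ corresponds to $(a,b)=(\beta,0)$, and $Q_4(\gamma)$ to $(a,b)=(0,\gamma)$. At these points the proof gives more than the strong type.

\begin{corollary}\label{cor:vertices}
Let $d\ge2$, $0\le\beta<1$ and $0<\gamma\le1$. Then $\M_E$ is of strong type at $Q_3(\beta)$ if and only if $N(E,\delta)\lesssim\delta^{-\beta}$, and at $Q_4(\gamma)$ if and only if $N(E\cap I,\delta)\lesssim(|I|/\delta)^\gamma$. In either case $\M_E$ then maps $L^{p,r}$ to $L^{q,r}$ for all $p\le r\le q$.
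\end{corollary}

The strong type bound at $Q_4(1)=P_4$ is the theorem of \cite{LZ}. Our proof does not use it.

\subsubsection*{Lorentz space estimates}
For the full interval we find all Lorentz space bounds at both off-diagonal vertices.

\begin{theorem}\label{thm:lorentz}
Let $1\le r,s\le\infty$.
\begin{enumerate}
\item[(i)] For $d\ge2$, $\M$ maps $L^{p_d,r}$ to $L^{q_d,s}$ if and only if $r\le s$, $r\le q_d$ and $s\ge p_d$.
\item[(ii)] For $d\ge3$, $\M$ maps $L^{d/(d-1),r}$ to $L^{d,s}$ if and only if $r=1$ and $s\ge d/(d-1)$.
\end{enumerate}
\end{theorem}

Thus $\M$ maps $L^{p_d}$ into the smaller space $L^{q_d,p_d}$, and it maps the larger space $L^{p_d,q_d}$ into $L^{q_d}$.

\subsubsection*{The diagonal}
For $p=q<d/(d-1)$, condition \eqref{eq:C2} reads $N(E,\delta)\lesssim\delta^{-(d-1)(p-1)}$. It characterizes boundedness on radial functions \cite{SWW97}, and it is sufficient for certain convex sequences \cite{STW}. Roos--Seeger \cite[Problem~3.2]{RSsurvey} conjectured that it is always sufficient. The next result shows that the assumption $p<q$ cannot be removed from Theorem~\ref{thm:main}.

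\begin{theorem}\label{thm:diagonal}
Let $d=2$ and $4/3<p<2$. There is a compact set $E\subset[1,2]$ with $N(E,\delta)\simeq\delta^{1-p}$ for which $\M_E$ is not of weak type $(p,p)$. For $p=3/2$ one may take the Cantor set $\{1+\sum_{i\ge1}\epsilon_i4^{-i}:\epsilon_i\in\{0,1\}\}$.
\end{theorem}

We do not obtain a characterization on the diagonal. In particular, we leave the conjecture open for $d\ge3$, and for $d=2$, $p\le4/3$.

\subsubsection*{Related work}
The critical exponent for $p=q$ was found by Seeger--Wainger--Wright \cite{SWW95}. Off-diagonal bounds for radial functions were studied by Beltran--Roos--Seeger \cite{BRS} and Zhao \cite{Zhao}. Up to factors $\delta^{-\eps}$, condition \eqref{eq:C1} is the inequality $\nu_E^\sharp(b)\le a+b$ for the Legendre--Assouad function of \cite{BRS}; conjectures in these terms are discussed in \cite{RSsurvey}. The examples that give the necessity in Theorem~\ref{thm:main} are known \cite{SWW97,AHRS,RS}. So is the sufficiency for $q<p'$, $p\ne d/(d-1)$; see \cite{AHRS}.

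Passing from restricted weak type to Lorentz bounds by showing that level sets of very different measure interact weakly is an idea of Christ \cite{Christ}. For averages over a paraboloid his method gives $L^p\to L^{q,r}$ for $r>p$. Positivity of the spherical means is used in a different way, for weighted estimates, in \cite{FLLRS}.

\subsubsection*{Outline of the proof}
Let $T_j$ be the part of a linearization of $\M_E$ at frequency $2^j$. An input living on a set of measure $\mu$ and an output living on a set of measure $\nu$ interact mainly at the frequency $\mu^{-1/p'}\nu^{-1/q}$. We show that different frequencies cannot be nearly extremal on the same set, on either side of the operator.

On the input side this follows from positivity. On the output side we need a gain from the interaction of a high and a low frequency, as in \cite{LZ}. There the gain comes from bilinear restriction and decoupling. Here it comes from the distribution of the radii $t(x)$. For $q>p'$, a $TT^*$ argument as in \cite{AHRS} shows that a nearly extremal set for the lower frequency has its radii in a few short intervals, and on such intervals the higher frequency is small. For $q=p'$ we use a stopping time argument instead.

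All this requires a sharp single frequency estimate slightly beyond $(p,q)$. For $p<2$ the $TT^*$ argument supplies it. In the plane one also needs $p\ge2$, and the fractal local smoothing estimates of \cite{LRZZ} do not cover the whole range when $b<1/2$. We obtain the required range from Wolff's bound for circle tangencies \cite{Wolff} by an induction on scales with no loss in the frequency.

\subsection*{Organization}
Section~\ref{sec:prelim} contains standard estimates and a summation lemma. The input side is treated in Section~\ref{sec:pos} and the output side in Section~\ref{sec:sep}. Section~\ref{sec:plane} proves the planar estimate. The upper bounds are assembled in Section~\ref{sec:proof}, and Section~\ref{sec:examples} contains the lower bounds and Theorem~\ref{thm:diagonal}.

\subsection*{Notation}
We put $\alpha=(d-1)/2$, so that
\begin{equation}\label{eq:ab}
 d-a=\frac qp,\qquad \alpha+b=\frac{\alpha q}{p'},\qquad a+2b=1+q\Big(d-1-\frac dp\Big).
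\end{equation}
Inside an operator or a norm, $P_j$ ($j\ge1$) is the Littlewood--Paley multiplier $\psi(2^{-j}|\xi|)$ with $\psi\in C_c^\infty((1/2,2))$, and $P_{\le J}f=f-\sum_{j>J}P_jf$. We fix $\widetilde\psi\in C_c^\infty((0,\infty))$ equal to one on $[1/2,2]$ and define $\widetilde P_j$ accordingly. We write $\|\cdot\|_{p,r}$ for the Lorentz norm. Dyadic intervals and cubes are half-open, and $\eps>0$ may change from line to line.

\section{Preliminary estimates}\label{sec:prelim}
In this section we linearize the maximal operator, recall the basic bounds at one frequency, and prove a summation lemma.

\subsection{Linearization}
Our upper bounds depend on $E$ only through the constants in the covering conditions. By monotone convergence we may therefore take $E$ finite. Fix a measurable function $t:\R^d\to E$ and set
\[
 Tf(x)=A_{t(x)}f(x),\qquad T_j=TP_j,\qquad S_J=\sum_{j>J}T_j=T-TP_{\le J}.
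\]
We work with bounded functions supported in sets of finite measure, so that all series converge in $L^2$. For a set $F$, a function $u$ and an interval $I$, let $F_I=F\cap t^{-1}(I)$ and $u_I=u\chi_{t^{-1}(I)}$. Let $E^j$ be the union of the dyadic intervals of length $2^{-j}$ that meet $E$. Then $w_j=|E^j|$ is nonincreasing and $w_j\simeq2^{-j}N(E,2^{-j})$.

For $1\le t\le2$, the kernels of $A_tP_j$ and $A_tP_{\le j}$ are bounded by
\begin{equation}\label{eq:kernel}
 C_N2^j(1+2^j||x|-t|)^{-N}.
\end{equation}
In particular
\begin{equation}\label{eq:low}
 |TP_{\le J}f|\lesssim2^J(1+|\cdot|)^{-d-1}*|f|.
\end{equation}
Since $p<q$, the operator $TP_{\le0}$ maps every $L^{p,r}$ to every $L^{q,s}$. It is thus enough to estimate $S_0$.

By stationary phase,
\begin{equation}\label{eq:wave}
 A_tP_j=2^{-j\alpha}\sum_\pm e^{\pm it|D|}h_\pm(t,D)P_j,
\end{equation}
where the functions $h_\pm(t,2^j\cdot)$ are supported in a fixed annulus and are smooth uniformly in $t$ and $j$. Let $\varphi_j(x)=2^{jd}(1+2^j|x|)^{-d-1}$. If $|t-t'|+|x-x'|\lesssim2^{-j}$, the kernel of $e^{\pm i(t-t')|D|}h_\pm(t,D)$ is $O(\varphi_j)$, and so
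\begin{equation}\label{eq:LC}
 |e^{\pm it|D|}h_\pm(t,D)P_jf(x)|\lesssim\varphi_j*|e^{\pm it'|D|}P_jf|(x').
\end{equation}

\begin{lemma}\label{lem:basic}
Let $j\ge1$.
\begin{enumerate}
\item[(i)] If $|I|=2^{-j}$ and $Q$ runs over the dyadic cubes of side $2^{-j}$, then
\[
 \sum_Q|Q|\sup_{x\in Q,\ t\in I\cap[1,2]}|A_tP_jf(x)|^2\lesssim2^{-j(d-1)}\|f\|_2^2.
\]
Hence, if $t(x)\in E'$ whenever $u(x)\neq0$,
\begin{equation}\label{eq:L2}
 \|T_j^*u\|_2^2\lesssim2^{-j(d-1)}N(E',2^{-j})\|u\|_2^2.
\end{equation}
The same holds for each of the two terms in \eqref{eq:wave}.
\item[(ii)] The kernel of $T_jT_j^*$ is $O\big(2^j(1+2^j|t(x)-t(y)|)^{-\alpha}\big)$.
\item[(iii)] If $(1/\tilde p,1/\tilde q)$ lies in the closed triangle $\Delta$ with vertices $(1,0)$, $(1,1)$ and $(\frac12,\frac12)$, then
\begin{equation}\label{eq:triangle}
 \|T_j\|_{L^{\tilde p}\to L^{\tilde q}}\lesssim w_j^{1/\tilde q}\,2^{j(d/\tilde p-d+1)}.
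\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), square \eqref{eq:LC}, integrate over $x'\in Q$ and use Plancherel's theorem. Part (ii) follows from \eqref{eq:wave} and the dispersive estimate for the wave equation. The bound in (iii) holds at the first two vertices by \eqref{eq:kernel} and at the third by \eqref{eq:L2}, and we interpolate.
\end{proof}

\subsection{A summation lemma}
A \emph{$p$-atom of size $\mu$} is a function bounded by $\mu^{-1/p}$ and supported in a set of measure at most $\mu$. Cutting $f$ at the heights $f^*(2^{-m})$, where $f^*$ is the decreasing rearrangement, gives
\begin{equation}\label{eq:atoms}
 f=\sum_{m\in\Z}c_mf_m,\qquad c_m\ge0,\qquad\|c\|_{\ell^r}\lesssim\|f\|_{p,r},
\end{equation}
with $p$-atoms $f_m$ of size $2^{-m}$; compare \cite{KT}. We also use the standard facts
\begin{equation}\label{eq:lor}
 \|g\|_{q,\infty}\simeq\sup_F|F|^{-1/q'}\!\int_F|g|,\qquad
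 \|g\|_{q,r}\lesssim\|g\|_{q,r_0}^{r_0/r}\|g\|_{q,\infty}^{1-r_0/r}\quad(r_0<r),
\end{equation}
and, for $\vartheta>1$ and $\delta,\kappa_0,\kappa_1>0$,
\begin{equation}\label{eq:geom}
 \sum_{j\in\Z}\min\{\kappa_02^j\delta,\ \kappa_1(2^j\delta)^{1-\vartheta}\}
 \lesssim\kappa_0^{1-1/\vartheta}\kappa_1^{1/\vartheta}.
\end{equation}
The next lemma replaces \cite[Lemma~2.3]{LZ}.

\begin{lemma}\label{lem:sum}
Let $1<q<\infty$, and let $1\le r\le q$ or $r=\infty$. Suppose that $g_m\ge0$ and $\|\min\{g_m,g_{m'}\}\|_{q,r}\le2^{-\eps|m-m'|}$ for all $m,m'\in\Z$. Then, for $c_m\ge0$,
\[
 \Big\|\sum_mc_mg_m\Big\|_{q,r}\lesssim\|c\|_{\ell^{\min\{q,r\}}}.
\]
\end{lemma}
\begin{proof}
We may assume that the sum is finite. Comparing each term with the largest one at a given point, we get
\[
 \sum_mc_mg_m\le\sum_{n\in\Z}\ \sup_m\,(c_m+c_{m+n})\min\{g_m,g_{m+n}\}.
\]
The distribution function of a supremum is at most the sum of the distribution functions. Hence $\|\sup_mG_m\|_{q,r}^\varrho\lesssim\sum_m\|G_m\|_{q,r}^\varrho$ with $\varrho=\min\{q,r\}$. The $n$-th term therefore has norm $O(2^{-\eps|n|}\|c\|_{\ell^\varrho})$, and $L^{q,r}$ is normable.
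\end{proof}

\section{Consequences of positivity}\label{sec:pos}
Here we reduce the endpoint bounds to two statements about single frequencies. Given $J\ge0$ and $B>0$, the first statement is
\begin{equation}\label{eq:H}
 \|T_j^*u\|_{p'/\vartheta}\lesssim B^\vartheta2^{j(1-\vartheta)}|F|^{1-\vartheta/q}
 \qquad\text{for }j>J,\ |u|\le\chi_F.
\end{equation}
It always holds for $\vartheta=0$, by \eqref{eq:kernel}. If it also holds for some $\vartheta\in(1,p')$, then H\"older's inequality gives, for a $p$-atom $f$ of size $\mu$ and a $q'$-atom $u$ of size $\nu$,
\begin{equation}\label{eq:pair}
 |\langle T_jf,u\rangle|\lesssim B\min\{2^j\delta,(2^j\delta)^{1-\vartheta}\},
 \qquad\delta=B^{-1}\mu^{1/p'}\nu^{1/q}.
\end{equation}

\begin{proposition}\label{prop:input}
Suppose that \eqref{eq:H} holds for some $\vartheta\in(1,p')$. If $u,u'$ are $q'$-atoms of sizes $\nu\le\nu'$, then
\begin{equation}\label{eq:input}
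 \|\min\{|S_J^*u|,|S_J^*u'|\}\|_{p',\infty}\lesssim B(\nu/\nu')^\eps.
\end{equation}
Consequently $\|S_Jf\|_{q,p}\lesssim B\|f\|_{p,1}$.
\end{proposition}
\begin{proof}
Let $G$ be a set of measure $\mu$. Define $\delta\le\delta'$ as in \eqref{eq:pair} from $\nu,\nu'$, and put $\rho=\delta/\delta'=(\nu/\nu')^{1/q}$. By \eqref{eq:lor} it suffices to find a partition $G=G_1\cup G_2$ such that
\[
 |\langle S_Jf_1,u\rangle|+|\langle S_Jf_2,u'\rangle|\lesssim B\rho^\eps
 \qquad\text{whenever }|f_i|\le\mu^{-1/p}\chi_{G_i}.
\]
Choose $k\in\Z$ with $2^{-k}\simeq(\delta\delta')^{1/2}$. By \eqref{eq:pair}, the frequencies $j>k$ contribute $O(B\rho^{(\vartheta-1)/2})$ to the second term. If $k\le J$ we may thus take $G_1=\emptyset$.

Let $k>J$ and $\kappa=\rho^{1/4}$. Let $G_1$ be the part of $G$ in the dyadic cubes of side $2^{-k}$ in which $G$ has density greater than $\kappa$. There are at most $2^{kd}\mu/\kappa$ such cubes, and each meets a sphere in a set of area $O(2^{-k(d-1)})$. Since $T$ is positive, this and \eqref{eq:low} give
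\[
 |S_Jf_1|\le T|f_1|+|TP_{\le J}f_1|\lesssim\kappa^{-1}2^k\mu^{1/p'}.
\]
Hence $|\langle S_Jf_1,u\rangle|\lesssim B\kappa^{-1}2^k\delta\simeq B\rho^{1/4}$.

The set $G_2$ has density at most $\kappa$ in every dyadic cube of side $2^{-k}$. So for $j\le k$ we have $\|\widetilde P_jf_2\|_\infty\lesssim\kappa\mu^{-1/p}$, while $\|\widetilde P_jf_2\|_1\lesssim\mu^{1/p'}$. Since $T_jf_2=T_j\widetilde P_jf_2$, the second bound in \eqref{eq:pair} for $\langle T_jf_2,u'\rangle$ improves by the factor $\kappa^{\vartheta/p'}$. By \eqref{eq:geom} the frequencies $J<j\le k$ contribute $O(B\kappa^{1/p'})$. This proves \eqref{eq:input}.

Now \eqref{eq:atoms} and Lemma~\ref{lem:sum} give $\|S_J^*u\|_{p',\infty}\lesssim B\|u\|_{q',p'}$ for all $u$. The last assertion follows by duality.
\end{proof}

The second statement is the following \emph{splitting property}: for all $j>k\ge1$, every set $F$ of finite measure has a partition $F=F_1\cup F_2$ such that
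\begin{equation}\label{eq:split}
 \|T_j^*u_1\|_{p'}+\|T_k^*u_2\|_{p'}\lesssim2^{-\eps(j-k)}|F|^{1/q'}
 \qquad\text{for }|u_i|\le\chi_{F_i}.
\end{equation}

\begin{proposition}\label{prop:both}
Suppose that \eqref{eq:H} holds with $J=0$, $B=1$ and some $\vartheta\in(1,p')$, and that \eqref{eq:split} holds. Then $S_0$ maps $L^{p,r}$ to $L^{q,r}$ for $p\le r\le q$.
\end{proposition}
\begin{proof}
Let $f,f'$ be $p$-atoms of sizes $\mu\le\mu'$, and let $|F|=\nu$. Define real numbers $j_0,k_0$ by $2^{-j_0}=\mu^{1/p'}\nu^{1/q}$ and $2^{-k_0}=(\mu')^{1/p'}\nu^{1/q}$. By \eqref{eq:pair} and \eqref{eq:split},
\[
 \nu^{-1/q'}\int_F\min\{|T_jf|,|T_kf'|\}\lesssim2^{-\eps\max\{|j-j_0|,\,|k-k_0|,\,|j-k|\}}.
\]
The minimum of two sums of nonnegative terms is at most the double sum of the minima. Summing in $j$ and $k$, we get
\begin{equation}\label{eq:output}
 \|\min\{|S_0f|,|S_0f'|\}\|_{q,\infty}\lesssim(\mu/\mu')^\eps.
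\end{equation}
By Proposition~\ref{prop:input} this minimum is bounded in $L^{q,p}$. By \eqref{eq:lor}, the estimate \eqref{eq:output} then holds in $L^{q,r}$ for every $r>p$, with a smaller $\eps$. Lemma~\ref{lem:sum} and \eqref{eq:atoms} give the claim for $p<r\le q$.

In particular $S_0^*$ maps $L^{q'}$ to $L^{p',q'}$. As $q'<p'$, \eqref{eq:lor} shows that \eqref{eq:input} holds in $L^{p'}$. By Lemma~\ref{lem:sum}, $S_0^*$ maps $L^{q',p'}$ to $L^{p'}$. This is the dual form of the case $r=p$.
\end{proof}

\section{Separation of frequencies}\label{sec:sep}
We now construct the partitions needed for \eqref{eq:split}, first for $q>p'$ and then for $q=p'$. Put
\[
 \Lambda_j=2^{j(2-p')}|F|^{2-p'/q}.
\]
For $\vartheta=p'/2$ and $B=1$, the estimate \eqref{eq:H} says that $\|T_j^*u\|_2^2\lesssim\Lambda_j$.

\subsection{Concentration of the radii}
\begin{lemma}\label{lem:conc}
Let $b>0$ and $a+b\le1$, and assume \eqref{eq:C1}. Then $\|T_j^*u\|_2^2\lesssim\Lambda_j$ for $|u|\le\chi_F$. Moreover, for $j>k\ge1$ there is a partition $F=F_1\cup F_2$ such that, for $|u_i|\le\chi_{F_i}$,
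\[
 \|T_j^*u_1\|_2^2\lesssim2^{-\eps(j-k)}\Lambda_j,\qquad
 \|T_k^*u_2\|_2^2\lesssim2^{-\eps(j-k)}\Lambda_k.
\]
\end{lemma}
\begin{proof}
Define $L_j$ by $(2^jL_j)^{\alpha+b}=2^{j(d-a)}|F|$. By \eqref{eq:ab}, for every $L>0$,
\[
 2^j(2^jL)^{-\alpha}|F|^2=(L/L_j)^{-\alpha}\Lambda_j,\qquad
 2^{-j(d-1-a)}(2^jL)^b|F|=(L/L_j)^b\Lambda_j.
\]
Partition $\R$ into intervals $I$ of length $L$ and expand $\|\sum_IT_j^*u_I\|_2^2$. We use the Cauchy--Schwarz inequality for equal or adjacent intervals and Lemma~\ref{lem:basic}(ii) for the others. This gives
\begin{equation}\label{eq:TT}
 \|T_j^*u\|_2^2\lesssim\sum_I\|T_j^*u_I\|_2^2+(L/L_j)^{-\alpha}\Lambda_j.
\end{equation}
If $L\le2^{-j}$ the sum can be omitted, because the kernel of $T_jT_j^*$ is $O(2^j)$. If $L>2^{-j}$ the sum is $O((L/L_j)^b\Lambda_j)$ by \eqref{eq:L2} and \eqref{eq:C1}. The choice $L=L_j$ proves the first assertion.

We have $L_j/L_k=2^{\tau(j-k)}$ with $\tau=(d-a)/(\alpha+b)-1$, and $\tau>0$ because $a+b<(d+1)/2$. Put $\Gamma=2^{\tau(j-k)/2}$ and $L=\Gamma L_k=L_j/\Gamma$. If $L\le2^{-j}$, take $F_1=\emptyset$. Then \eqref{eq:TT} at frequency $2^k$, without the sum, gives the bound $\Gamma^{-\alpha}\Lambda_k$.

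If $L>2^{-j}$, let $\kappa=\Gamma^{-b/2}$ and let $F_1$ be the union of those $F_I$ for which $|F_I|>\kappa|F|$. There are at most $1/\kappa$ of them, so \eqref{eq:L2} and \eqref{eq:C1} give
\[
 \|T_j^*u_1\|_2^2\lesssim\kappa^{-1}\Gamma^{-b}\Lambda_j=\kappa\Lambda_j.
\]
For $u_2$ we use \eqref{eq:TT} and apply the first assertion on each remaining $F_I$:
\[
 \|T_k^*u_2\|_2^2\lesssim2^{k(2-p')}\sum_{|F_I|\le\kappa|F|}|F_I|^{2-p'/q}+\Gamma^{-\alpha}\Lambda_k
 \le(\kappa^{1-p'/q}+\Gamma^{-\alpha})\Lambda_k.
\]
Since $p'<q$, this completes the proof.
\end{proof}

\subsection{A stopping time argument}
The next lemma holds for every $E$. It is useful when $w_j$ decays.

\begin{lemma}\label{lem:stop}
Let $J\ge1$ and $0<\kappa\le1$. Every set $F$ of finite measure has a partition $F=F_1\cup F_2$ such that, for $|u_i|\le\chi_{F_i}$,
\begin{align}
 \|T_j^*u_1\|_\infty&\lesssim\kappa2^j|F|&&(j\ge J),\label{eq:stop1}\\
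 \|T_k^*u_2\|_2^2&\lesssim2^{-k(d-2)}(\kappa w_k+\kappa^{-2}w_J)|F|&&(k\ge1).\label{eq:stop2}
\end{align}
\end{lemma}
\begin{proof}
Call a dyadic interval $I$ \emph{light} if $|I\cap E^J|\le\kappa^2|I|$. Select a dyadic cube $Q\times I\subset\R^{d+1}$ of side $2^{-k}$, $1\le k\le J$, if $I$ is light and $|F_I\cap Q|>\kappa|Q|$. Let $F_1$ be the union of the sets $F_I\cap Q$ over the maximal selected cubes. These sets are disjoint, so $\sum|Q|\le|F|/\kappa$, the sum being over the maximal cubes.

Every sphere meets $Q$ in area $O(|I|^{d-1})$. Use polar coordinates about $y$, and cover $E\cap I$ by the intervals of length $2^{-J}$ that make up $I\cap E^J$. For $j\ge J$ this gives
\[
 \int_Q\sup_{t\in E\cap I}2^j(1+2^j||x-y|-t|)^{-2}\,dx
 \lesssim2^j|I|^{d-1}|I\cap E^J|\le\kappa^22^j|Q|.
\]
Summing over the maximal cubes and using \eqref{eq:kernel}, we obtain \eqref{eq:stop1}.

For $k>J$, \eqref{eq:stop2} follows from \eqref{eq:L2} since $w_k\le w_J$. Let $k\le J$. If $x\in F_2$, the cube $Q\times I$ of side $2^{-k}$ that contains $(x,t(x))$ is not selected. So either $I$ is not light, or $|F_I\cap Q|\le\kappa|Q|$. At most $\kappa^{-2}2^kw_J$ intervals of length $2^{-k}$ are not light, and $2^kw_k$ of them meet $E$. By Lemma~\ref{lem:basic}(i),
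\[
 \int_{F_2}|T_kg|^2\lesssim(\kappa^{-2}2^kw_J+\kappa2^kw_k)\,2^{-k(d-1)}\|g\|_2^2,
\]
and \eqref{eq:stop2} follows by duality.
\end{proof}

\section{Estimates in the plane}\label{sec:plane}
Lemma~\ref{lem:conc} gives \eqref{eq:H} for $\vartheta=p'/2$, which exceeds one only if $p<2$. For $d=2$ we need the following extension.

\begin{proposition}\label{prop:plane}
Let $d=2$ and $b>0$, and assume \eqref{eq:C1}. Then \eqref{eq:H} holds with $J=0$ and $B=1$ whenever $2+3b<q/\vartheta<2+4b$.
\end{proposition}

\subsection{Circle tangencies}
We consider circles in a small fixed neighborhood of the unit circle, with the distance $|x-x'|+|r-r'|$ between the pairs (center, radius). For $\delta\le\tau$, a \emph{$(\delta,\tau)$-rectangle} is the $\delta$-neighborhood of an arc of length $(\delta/\tau)^{1/2}$ of such a circle. A circle is \emph{tangent} to the rectangle if its $C\delta$-neighborhood contains the rectangle. Two rectangles are \emph{comparable} if they lie in a common $(C'\delta,\tau)$-rectangle. Here $C,C'$ are suitable absolute constants.

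\begin{citedtheorem}[Wolff {\cite[Lemma~1.4]{Wolff}}]
Let $\mathcal Z_1,\mathcal Z_2$ be $\delta$-separated families of circles, each of diameter at most $\tau$. Suppose that all distances between a circle of $\mathcal Z_1$ and a circle of $\mathcal Z_2$ lie in $[\tau,100\tau]$. Then a collection of pairwise incomparable $(\delta,\tau)$-rectangles, each tangent to a circle of $\mathcal Z_1$ and to a circle of $\mathcal Z_2$, has $O_\eps((\#\mathcal Z_1+\#\mathcal Z_2)^{3/2+\eps})$ elements.
\end{citedtheorem}

It is important that this bound does not involve $\delta$. For $\varrho>0$ and $(y,\omega)\in\R^2\times\Sph^1$ define the plank
\[
 \Pi_\varrho(y,\omega)=\{(x,t)\in\R^2\times[0,1]:|(y-x)\cdot\omega-t|\le\varrho,\ |(y-x)\cdot\omega^\perp|\le\varrho^{1/2}\}.
\]

\begin{lemma}\label{lem:planks}
Let $\lambda_1,\lambda_2$ be measures of mass at most one on $\R^2\times[0,1]$, carried by two time intervals at distance at least $h>0$. Then, for $K\ge1$ and $\varrho>0$,
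\[
 |\{(y,\omega):\lambda_i(\Pi_\varrho(y,\omega))\ge1/K,\ i=1,2\}|\lesssim_{h,\eps}\varrho^2K^{3/2+\eps}.
\]
\end{lemma}
\begin{proof}
Let $Z_1,Z_2$ be finite sets whose times lie in the two intervals. We claim that the set of $(y,\omega)$ whose plank meets both $Z_1$ and $Z_2$ has measure $O(\varrho^2(\#Z_1+\#Z_2)^{3/2+\eps})$. If $\varrho\gtrsim_h1$ this is clear, since the planks through one point have measure $O(\varrho^{3/2})$.

For small $\varrho$ the planks have bounded diameter. Cutting into cubes and translating, we may assume that each $Z_i$ lies in one cube of side $h/100$ at distance $O(1)$ from the origin. Associate to $(x,t)$ the circle with center $\eta x$ and radius $1+\eta t$, where $\eta$ is a small constant. The two families of circles satisfy the diameter and distance conditions of Wolff's theorem with some $\tau\simeq_h1$. If $(x,t)\in\Pi_\varrho(y,\omega)$, the circle passes within $O(\varrho)$ of the point $\eta y+\omega$, with normal $\omega+O(\varrho^{1/2})$. So if the plank meets both sets, the two circles are tangent to a common $(\delta,\tau)$-rectangle near this point, where $\delta$ is a large multiple of $\varrho$. We arrange $\delta$-separation by passing to $\varrho$-nets and splitting them into boundedly many families. The pairs $(y,\omega)$ that give a rectangle comparable to a fixed one have measure $O(\varrho^2)$: the direction $\omega$ is determined up to $O(\varrho^{1/2})$, and then $y$ lies in a set of area $O(\varrho^{3/2})$. Wolff's theorem, applied to a maximal incomparable collection, proves the claim.

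We finish by random sampling. Let $Z_i$ consist of $\lceil K\rceil$ independent points distributed according to the normalization of $\lambda_i$. A plank of mass at least $1/K$ for both measures meets both sets with probability at least $(1-1/e)^2$. Taking expectations in the claim proves the lemma.
\end{proof}

\subsection{Wave packets}
We treat the term with the sign $+$ in \eqref{eq:wave}; for the other, replace $\omega$ by $-\omega$ below. Dilate $x$ and $t$ by $2^j$, keeping the notation $u$, $F$, $t(\cdot)$ for the dilated objects. Put $R=2^{j+2}$, $A=2^{ja}$, and let $n$ be the measure of the dilated set $F$. Then $t(x)\in[0,R)$, and the term to be estimated is $2^{-j/2}v(2^j\cdot)$, where
\[
 \widehat v(\xi)=\int u(x)h(x,\xi)e^{-i(x\cdot\xi+t(x)|\xi|)}\,dx
\]
and the functions $h(x,\cdot)$ are uniformly smooth and supported in $\{1/2\le|\xi|\le2\}$. Define $v_I$ in the same way from $u_I$. By \eqref{eq:L2} and \eqref{eq:C1},
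\begin{equation}\label{eq:vI}
 \|v_I\|_2^2\lesssim A|I|^b|F_I|\qquad(|I|\ge1).
\end{equation}
We shall prove
\begin{equation}\label{eq:goal}
 \|v\|_r^r\lesssim R^{1-r/2}\,n^r(A/n)^{1/(1+2b)},\qquad\frac{2+3b}{1+2b}<r<2.
\end{equation}
Since $q/p'=1+2b$ and $2-a=q/p$, the choice $r=p'/\vartheta$ gives Proposition~\ref{prop:plane} after undoing the dilation.

Fix $\phi\in C_c^\infty((-1,1))$ with integral one. For $\ell\ge1$ let $\Psi_{\ell,\omega}$ be the multiplier with symbol $\ell^{1/2}\phi(\ell^{1/2}\angle(\xi,\omega))\widetilde\psi(|\xi|)$, where $\angle$ is the signed angle. Thus $\int\Psi_{\ell,\omega}v_I\,d\omega=v_I$. For a dyadic interval $I\subset[0,R)$ of length $\ell\ge1$ and left endpoint $t_I$, put
\[
 W_Ig(y,\omega)=\Psi_{\ell,\omega}e^{it_I|D|}g(y),\qquad dm_\ell=\ell^{-1/2}\,dy\,d\omega.
\]
By Plancherel's theorem, $\|W_Ig\|_{L^2(m_\ell)}\lesssim\|g\|_2$. The phase $s(|\xi|-\xi\cdot\omega)$, $|s|\le\ell$, has bounded derivatives in the variables $\xi\cdot\omega$ and $\ell^{1/2}\xi\cdot\omega^\perp$ on the support of the symbol. Integration by parts therefore gives, for $I'\subset I$,
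\begin{equation}\label{eq:packet}
 |W_Iv_{I'}(y,\omega)|\lesssim_N\int_{F_{I'}}
 \Big(1+|(y-x)\cdot\omega-t(x)+t_I|+\frac{|(y-x)\cdot\omega^\perp|}{\ell^{1/2}}\Big)^{-N}dx.
\end{equation}
In particular $W_Iv_{I'}$ has norm $O(|F_{I'}|)$ in $L^1(m_\ell)$ and in $L^\infty$. For the same reason, $\Psi_{\ell,\omega}e^{is|D|}$ has a kernel of $L^1$ norm $O(\ell^{1/2})$ for $|s|\le\ell$.

\begin{lemma}\label{lem:packets}
Let $I',I''\subset I$ be dyadic intervals of length $\ell'\ge1$, and let $|I|=\ell$.
\begin{enumerate}
\item[(i)] We have $W_Iv_{I'}=\mathcal SW_{I'}v_{I'}$, where $\mathcal S$ is linear and has norm $O(1)$ from $L^r(m_{\ell'})$ to $L^r(m_\ell)$ for $1\le r\le2$.
\item[(ii)] If $I=[0,R)$ and $1\le r\le2$, then $\|v\|_r\lesssim R^{1/r-1/2}\|W_Iv\|_{L^r(m_R)}$.
\item[(iii)] If $\dist(I',I'')\ge\ell'$, then
\[
 \int|W_Iv_{I'}||W_Iv_{I''}|\,dm_\ell\lesssim(\ell')^{-1/2}|F_{I'}||F_{I''}|.
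\]
\item[(iv)] If $\dist(I',I'')\ge\ell'=\ell/H$ and $r_0>3/2$, then
\[
 \int\min\{|W_Iv_{I'}|,|W_Iv_{I''}|\}^{r_0}\,dm_\ell\lesssim_{H,r_0}\ell^{-1/2}|F_I|^{r_0}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take
\[
 \mathcal Sg(\cdot,\omega)=\Psi_{\ell,\omega}e^{i(t_I-t_{I'})|D|}
 \int_{|\angle(\omega',\omega)|\le2(\ell')^{-1/2}}g(\cdot,\omega')\,d\omega'.
\]
The $L^1$ bound follows from the kernel estimate. The $L^2$ bound follows from the Cauchy--Schwarz inequality in $\omega'$ and the inequality $\ell^{-1/2}\int\|\Psi_{\ell,\omega}f\|_2^2\,d\omega\lesssim\|f\|_2^2$. We interpolate.

For (ii), let $\Psi'_\omega$ be a smooth cutoff to a sector of width $O(R^{-1/2})$, equal to one on the support of the symbol of $\Psi_{R,\omega}$. The map $g\mapsto\int\Psi'_\omega g(\cdot,\omega)\,d\omega$ sends $W_Iv$ to $v$. Its norm is $O(R^{1/2})$ from $L^1(m_R)$ to $L^1$, and $O(1)$ from $L^2(m_R)$ to $L^2$.

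For (iii), insert \eqref{eq:packet} and integrate in $y$. A pair of points $x\in F_{I'}$, $x'\in F_{I''}$ contributes at most a constant times
\[
 \int_{\Sph^1}(1+|(x-x')\cdot\omega+t(x)-t(x')|)^{-2}\,d\omega\lesssim|t(x)-t(x')|^{-1/2}.
\]

For (iv), suppose that the minimum exceeds $|F_I|/K$ at $(y,\omega)$; then $K\gtrsim1$. Take $N>1/\eps$ in \eqref{eq:packet}. The points $x$ at which the expression in parentheses exceeds a large multiple of $K^\eps$ contribute less than $|F_I|/(2K)$. The other points form subsets of $F_{I'}$ and $F_{I''}$ of measure $\gtrsim|F_I|/K$. The map $x\mapsto\ell^{-1}(x,t(x)-t_I)$ sends them into $\Pi_\varrho(y/\ell,\omega)$ with $\varrho\simeq K^{2\eps}/\ell$. By Lemma~\ref{lem:planks}, the set of such $(y,\omega)$ has $m_\ell$-measure
\[
 O_H(\ell^{3/2}\varrho^2K^{3/2+\eps})=O_H(\ell^{-1/2}K^{3/2+5\eps}).
\]
Choosing $3/2+5\eps<r_0$ and integrating over the levels gives (iv).
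\end{proof}

\subsection{Induction on scales}
We now prove \eqref{eq:goal}. Let $C_*$ be a constant with $|W_{[0,R)}v|\le C_*n$. Fix $r_0\in(3/2,2)$ and a level $c=C_*n/K$ with $K\ge1$. For dyadic $1\le\ell\le R$ put
\[
 \Phi(z)=\min\{|z/c|^2,|z/c|^{r_0}\},\qquad
 D(\ell)=\sum_{|I|=\ell}\int\Phi(W_Iv_I)\,dm_\ell.
\]
From \eqref{eq:vI}, and from the $L^1$ and $L^\infty$ bounds following \eqref{eq:packet},
\begin{equation}\label{eq:base}
 D(\ell)\lesssim A\ell^bK^2/n,\qquad D(1)\lesssim K^{r_0}.
\end{equation}
Split $W_{I'}v_{I'}$ at height $c$, and apply Lemma~\ref{lem:packets}(i) in $L^2$ to the lower part and in $L^{r_0}$ to the upper part. This gives
\begin{equation}\label{eq:transfer}
 \int\Phi(W_Iv_{I'})\,dm_{|I|}\lesssim\int\Phi(W_{I'}v_{I'})\,dm_{|I'|}\qquad(I'\subset I).
\end{equation}

We compare two scales in two ways. First let $H$ be a large power of two, let $|I|=H\ell$, and write $z_{I'}=W_Iv_{I'}$ for the $H$ dyadic subintervals of length $\ell$. As in the broad--narrow decomposition of \cite{BG},
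\[
 |W_Iv_I|\le3\max_{I'}|z_{I'}|+H\max_{\dist(I',I'')\ge\ell}\min\{|z_{I'}|,|z_{I''}|\}.
\]
By \eqref{eq:transfer} and Lemma~\ref{lem:packets}(iv),
\begin{equation}\label{eq:step}
 D(H\ell)\le C_0D(\ell)+C_H\ell^{-1/2}K^{r_0},
\end{equation}
where $C_0\ge2$ does not depend on $H$. Second, let $I=[0,R)$ and let $\ell\le R$ be arbitrary. With the same notation,
\[
 |W_Iv|^2\le3\sum_{I'}|z_{I'}|^2+\sum_{\dist(I',I'')\ge\ell}|z_{I'}||z_{I''}|.
\]
As a function of $|z|^2$, $\Phi$ is concave and hence subadditive. So \eqref{eq:transfer} and Lemma~\ref{lem:packets}(iii) give
\begin{equation}\label{eq:jump}
 D(R)\lesssim D(\ell)+\ell^{-1/2}K^2.
\end{equation}

Define $L$ and $\Theta$ by $\Theta=AL^bK^2/n=L^{-1/2}K^{r_0}$. Then
\[
 \Theta=(A/n)^{1/(1+2b)}K^{r_1},\qquad r_1=\frac{2+2br_0}{1+2b}.
\]
We claim that $D(R)\lesssim_\eps K^\eps\Theta$. If $L\ge R$ this follows from \eqref{eq:base}. Otherwise choose a dyadic $\ell_0\in[1,R]$ with $\ell_0\simeq\max\{L,1\}$. By \eqref{eq:base}, $D(\ell_0)\lesssim\Theta$. Take $H$ so large that $C_0^2\le H^\eps$, and let $k\ge0$ be the largest integer with $H^k\le K^2$ and $\ell:=H^k\ell_0\le R$. Iterating \eqref{eq:step} gives
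\[
 D(\ell)\lesssim_HC_0^k\Theta\le K^\eps\Theta.
\]
If $H\ell>R$, then $D(R)\lesssim_HD(\ell)$ by \eqref{eq:transfer}. If not, then $\ell\gtrsim_HK^2L$, so the last term of \eqref{eq:jump} is $O_H(KL^{-1/2})=O_H(\Theta)$. This proves the claim.

By Chebyshev's inequality,
\[
 m_R\{|W_{[0,R)}v|>C_*n/K\}\lesssim(A/n)^{1/(1+2b)}K^{r_1+\eps}\qquad(K\ge1).
\]
Given $r$ as in \eqref{eq:goal}, choose $r_0$ close to $3/2$ and $\eps$ small, so that $r_1+\eps<r$. Integrating over the levels and applying Lemma~\ref{lem:packets}(ii) gives \eqref{eq:goal}. This completes the proof of Proposition~\ref{prop:plane}.

\section{Proof of the upper bounds}\label{sec:proof}
We prove the sufficiency in Theorem~\ref{thm:main} case by case. The upper bounds in Corollary~\ref{cor:vertices} and Theorem~\ref{thm:lorentz} are obtained along the way.

\subsection{The case \texorpdfstring{$q>p'$}{q>p'}}
Here $b>0$, and \eqref{eq:C1} with $|I|=\delta$ forces $a\ge0$. The conditions $a\ge0$ and $a+b\ge1$ place $(1/p,1/q)$ in $\mathcal H_d\setminus[P_2,P_3]$. By \eqref{eq:known} we may therefore assume that $a+b<1$ or $(a,b)=(0,1)$. We first check \eqref{eq:H} with $J=0$, $B=1$ and some $\vartheta\in(1,p')$.

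If $p<2$, take $\vartheta=p'/2$ and use Lemma~\ref{lem:conc}. This covers $d\ge3$, because $p\ge2$ would give $a+b\ge d-1+(\alpha-1)(q/p-1)\ge2$.

If $d=2$, $p\ge2$ and $a+b<1$, then $q=3+2b-a>2+3b$ and $q=p'(1+2b)\le2+4b$. So Proposition~\ref{prop:plane} applies with some $\vartheta>1$.

If $d=2$ and $(a,b)=(0,1)$, then $(p,q)=(5/2,5)$. We use Lee's estimate \cite[Proposition~1.2]{Lee}:
\[
 \|e^{\pm it|D|}P_jf\|_{L^{\tilde q}(\R^2\times[1,2])}\lesssim2^{j(3/2-6/\tilde q)}\|f\|_{\tilde p},
 \qquad\frac1{\tilde p}+\frac3{\tilde q}=1,\quad\tilde q>\frac{14}3.
\]
Averaging \eqref{eq:LC} in $t'$ gives $\|T_j\|_{L^{\tilde p}\to L^{\tilde q}}\lesssim2^{j(1-5/\tilde q)}$. This implies \eqref{eq:H} with $\vartheta=5/\tilde q$, and we take $14/3<\tilde q<5$.

In all cases Lemma~\ref{lem:conc} gives a partition on which \eqref{eq:H} at the parameter $p'/2$ improves by $2^{-\eps(j-k)}$. The parameter $1$ lies between $0$ and $p'/2$ if $p\le2$, and between $p'/2$ and $\vartheta$ if $p>2$. H\"older's inequality thus gives \eqref{eq:split}. By Proposition~\ref{prop:both}, $\M_E$ maps $L^{p,r}$ to $L^{q,r}$ for $p\le r\le q$, and in particular $L^p$ to $L^q$. The bounds in Theorem~\ref{thm:lorentz}(i) follow from the case $(a,b)=(0,1)$ with second index $\max\{r,p_d\}$.

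\subsection{The case \texorpdfstring{$q\le p'$, $p\ne d/(d-1)$}{q<=p', p not d/(d-1)}}
Now $(1/p,1/q)\in\Delta$. If $p>d/(d-1)$, the bounds \eqref{eq:triangle} are summable in $j$. Let $p<d/(d-1)$. Then $\beta=a+2b<1$ by \eqref{eq:ab}, and \eqref{eq:C2} says that $w_j\lesssim2^{-j(1-\beta)}$.

For $q<p'$ we recall the argument of \cite{AHRS}. By \eqref{eq:triangle}, $T_j$ has norm $O(2^{je})$ on $\Delta$, where $e=d/\tilde p-d+1-(1-\beta)/\tilde q$. The line $e=0$ is neither horizontal nor vertical and passes through the interior point $(1/p,1/q)$. Bourgain's summation argument \cite{B85} gives restricted weak type on a segment of this line around the point. The Marcinkiewicz theorem then gives strong type.

For $q=p'$ we have $b=0$, $a=\beta$ and $p'-2=d-1-a>0$. By \eqref{eq:L2}, the estimate \eqref{eq:H} holds with $J=0$, $B=1$ and $\vartheta=p'/2>1$. Given $j>k$, apply Lemma~\ref{lem:stop} with $J=j$ and $\kappa=2^{-(j-k)(1-a)/3}$. It gives
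\[
 \|T_j^*u_1\|_\infty\lesssim\kappa2^j|F|,\qquad\|T_k^*u_2\|_2^2\lesssim\kappa\Lambda_k.
\]
These improve \eqref{eq:H} at the parameters $0$ and $p'/2$, respectively. So \eqref{eq:split} follows from H\"older's inequality, and Proposition~\ref{prop:both} applies again.

\subsection{The case \texorpdfstring{$q\le p'$, $p=d/(d-1)$}{q<=p', p=d/(d-1)}}
Here $d\ge3$ and $p'=d$. When $q=d$, \eqref{eq:L2} gives \eqref{eq:H} for every $E$ and $J\ge0$, with $\vartheta=d/2$ and any $B\gtrsim w_J^{1/d}$. Proposition~\ref{prop:input} yields
\begin{equation}\label{eq:P3}
 \|S_Jf\|_{d,p}\lesssim w_J^{1/d}\|f\|_{p,1}.
\end{equation}
For $J=0$ this is the upper bound in Theorem~\ref{thm:lorentz}(ii).

Assume now \eqref{eq:C3}, that is, $w_j\lesssim j^{-q/d}$. Decompose $f$ as in \eqref{eq:atoms} with $r=p$, and fix $i_0$ with $2^{i_0}\ge2d$. The sum of the terms with $m<2^{i_0}$ has $L^q$ norm $O(\|f\|_p)$, and $\M$ is bounded on $L^q$ by \eqref{eq:known}. For $i\ge i_0$ put
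\[
 f^i=\sum_{2^i\le m<2^{i+1}}c_mf_m,\qquad
 \gamma_i=\Big(\sum_{2^i\le m<2^{i+1}}c_m^p\Big)^{1/p},\qquad J_i=\Big\lfloor\frac{2^i}{2d}\Big\rfloor.
\]
The coefficients $c_m$ in $f^i$ have sum at most $2^{i/d}\gamma_i$. Since $\|f_m\|_1\le2^{-m/d}$, \eqref{eq:low} gives $\|TP_{\le J_i}f^i\|_q\lesssim2^{-J_i}\|f\|_p$, which is summable. Let $g_i=|S_{J_i}f^i|/\gamma_i$, or $g_i=0$ if $\gamma_i=0$. As $\|\gamma\|_{\ell^q}\lesssim\|f\|_p$, Lemma~\ref{lem:sum} reduces matters to
\begin{equation}\label{eq:blocks}
 \|\min\{g_i,g_{i'}\}\|_q\lesssim2^{-\eps(i-i')}\qquad(i\ge i').
\end{equation}

Suppose first that $q<d$. For $p<\tilde q<d$ the point $(1/p,1/\tilde q)$ is interior to $\Delta$. By \eqref{eq:triangle} with $\tilde p$ on either side of $p$,
\[
 \|T_jf_m\|_{\tilde q}\lesssim w_j^{1/\tilde q}2^{-\eps|jd-m|}.
\]
Summing in $j>J_i$ and in $m$ gives $\|g_i\|_{\tilde q}\lesssim2^{i(1-q/\tilde q)/d}$. Use this for $g_i$ with $1/\tilde q=1/q+\eta$ and for $g_{i'}$ with $1/\tilde q=1/q-\eta$, where $\eta>0$ is small. Then \eqref{eq:blocks} follows from $\min\{g_i,g_{i'}\}\le(g_ig_{i'})^{1/2}$ and H\"older's inequality.

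Suppose next that $q=d$. By \eqref{eq:P3}, $\|g_i\|_{q,p}\lesssim1$. So by \eqref{eq:lor} it suffices to prove \eqref{eq:blocks} in $L^{q,\infty}$. Given $F$, apply Lemma~\ref{lem:stop} with $J=J_i$ and $\kappa=(J_{i'}/J_i)^{1/3}$. On $F_1$, for $j>J_i$, the first bound in \eqref{eq:pair} with $B=J_i^{-1/d}$ improves by $\kappa$. For $k>J_{i'}$ we have $\kappa w_k+\kappa^{-2}w_{J_i}\lesssim\kappa/J_{i'}$. So on $F_2$ the second bound in \eqref{eq:pair} with $B=J_{i'}^{-1/d}$ improves by $\kappa^{1/2}$. Summing over the frequencies by \eqref{eq:geom}, and then over $m$, we get
\[
 \int_{F_1}g_i+\int_{F_2}g_{i'}\lesssim(\kappa^{1-2/d}+\kappa^{1/d})|F|^{1/q'}.
\]
Since $\kappa\simeq2^{-(i-i')/3}$, this proves \eqref{eq:blocks}.

\section{Lower bounds}\label{sec:examples}
We complete the proofs with two standard families of examples. In both, $\delta^{1/2}\le\theta\le1$ and $C$ is a large constant.

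\emph{Caps.} Let $I=[t_0,t_0+\delta/\theta^2]\subset[1,2]$ and
\[
 G=\{y:||y|-t_0|<C\delta,\ |y+t_0e_1|<C\theta\}.
\]
Suppose that $t\in I$, $|x_1-(t-t_0)|\le\delta$, $|x'|\le\delta/\theta$ and $|\omega-e_1|\le\theta$, where $x=(x_1,x')$. Then $z=x-(t-t_0)\omega$ satisfies $z\cdot\omega=O(\delta)$ and $|z|=O(\delta^{1/2})$, so $x-t\omega=z-t_0\omega\in G$. Hence $\M_E\chi_G\gtrsim\theta^{d-1}$ on a set $F$, with
\begin{equation}\label{eq:caps}
 |G|\simeq\delta\theta^{d-1},\qquad|F|\simeq N(E\cap I,\delta)\,\delta(\delta/\theta)^{d-1}.
\end{equation}

\emph{Plates.} Let $\delta\le1/2$ and $G_{\delta,\theta}=\{y:|y_1|<C\delta,\ |y'|<C\delta/\theta\}$. Suppose that $t\in[1,2]$, $||x|-t|\le\delta$ and $|x/|x|-e_1|\le4\theta$. Then $x-t\omega\in G_{\delta,\theta}$ whenever $|\omega-x/|x||\le\delta/\theta$, and so
\begin{equation}\label{eq:plates}
 A_t\chi_{G_{\delta,\theta}}(x)\gtrsim(\delta/\theta)^{d-1}.
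\end{equation}

\subsection{The covering conditions}
Testing \eqref{eq:bound} on the caps gives \eqref{eq:C1}. Testing it on $G_{\delta,1}$ gives $\delta^{d-1}(\delta N(E,\delta))^{1/q}\lesssim\delta^{d/p}$, which is \eqref{eq:C2} by \eqref{eq:ab}. For $p=d/(d-1)$ let
\[
 f=\sum_{j=1}^n2^{j(d-1)}\chi_{G_{2^{-j},1}}.
\]
Then $\|f\|_{p,r}\simeq n^{1/r}$, and $\M_Ef(x)\gtrsim n$ whenever $\dist(|x|,E)<2^{-n}$. For $r=p$ this gives $nw_n^{1/q}\lesssim n^{1/p}$, which is \eqref{eq:C3}. Theorem~\ref{thm:main} and Corollary~\ref{cor:vertices} are proved.

\subsection{The Lorentz exponents}
Let $E=[1,2]$. The last example shows that $r=1$ is necessary in Theorem~\ref{thm:lorentz}(ii). The caps at $P_4$ and the plates at $P_3$ give sets with $\M\chi_G\gtrsim|G|^{1/p}|F|^{-1/q}$ on $F$. The pair $(|G|,|F|)$ is comparable to $(\delta\theta^{d-1},\delta^d\theta^{-d-1})$ in the first case and to $(\delta^d\theta^{1-d},\theta^{d-1})$ in the second. In logarithmic coordinates both maps of $(\delta,\theta)$ are linear and invertible, and the parameter region contains arbitrarily large discs. So we can choose $n$ pairs $(G_i,F_i)$ in which each of the sequences $|G_i|$ and $|F_i|$ is, up to constants, either constant or geometric with ratio $1/2$, as we please.

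Translate the pairs far apart and put $f=\sum_i|G_i|^{-1/p}\chi_{G_i}$. Then $\|f\|_{p,r}\simeq n^{1/p}$ or $n^{1/r}$, according as $|G_i|$ is constant or geometric. Likewise $\|\M f\|_{q,s}\gtrsim n^{1/q}$ or $n^{1/s}$. This forces $s\ge p$, $r\le q$ and $r\le s$, and completes the proof of Theorem~\ref{thm:lorentz}.

\subsection{Proof of Theorem~\ref{thm:diagonal}}
Let $\beta=p-1$ and $\Sigma=\{i\ge1:\lfloor\beta i\rfloor>\lfloor\beta(i-1)\rfloor\}$. With digits $\epsilon_i\in\{0,1\}$, put
\[
 E=\Big\{1+\sum_{i\in\Sigma}\epsilon_i2^{-i}\Big\},\qquad
 X=\Big\{\sum_{i\ge1,\ i\notin\Sigma}\epsilon_i2^{-i}\Big\}.
\]
Then $N(E,\delta)\simeq\delta^{-\beta}$ and $N(X,\delta)\simeq\delta^{\beta-1}$. For $\beta=1/2$, $E$ is the Cantor set in the statement. Splitting the binary digits of $z\in[0,1)$ gives $1+z=y(z)+\rho(z)$ with $y(z)\in X$ and $\rho(z)\in E$. We show that this tiling survives for $n$ generations when it is viewed from an angle $O(n^{-1/2})$.

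Let $n$ be large, $\theta=(8n)^{-1/2}$ and $|x_2|\le\theta$. Put
\[
 \Xi(z)=y(z)+(\rho(z)^2-x_2^2)^{1/2},
\]
so that the circle of radius $\rho(z)$ about $(\Xi(z),x_2)$ passes through $y(z)e_1$. The function $(\rho^2-x_2^2)^{1/2}-\rho$ has derivative at most $\theta^2$ in absolute value on $[1,2]$. Hence, if $z$ and $z'$ first differ in the $i$-th digit,
\[
 |\Xi(z)-\Xi(z')-(z-z')|\le2^{1-i}\theta^2.
\]
Let $Z$ be the set of $z\in[0,1)$ with $\dist(z,2^{-i}\Z)\ge2^{1-i}\theta^2$ for $1\le i\le n$. Then $|Z|\ge1-4n\theta^2=1/2$. Suppose that $z,z'\in Z$ and $|z-z'|\ge2^{-n}$. Their first differing digit has index $i\le n$, and a point of $2^{-i}\Z$ lies between them. So $|z-z'|\ge2^{2-i}\theta^2$, and therefore
\[
 |\Xi(z)-\Xi(z')|\ge|z-z'|/2.
\]
It follows that the $2^{-n}$-neighborhood of $\Xi(Z)$ has length $\gtrsim1$.

Let $\Omega$ be the compact set of $x\in\R^2$ with $|x_2|\le\theta$ for which there are $y\in X$ and $t\in E$ with $x_1-y\ge1/2$ and $||x-ye_1|-t|\le2^{-n}$. Integrating in $x_2$, we have shown that $|\Omega|\gtrsim\theta$. Put
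\[
 f=\sum_{n/2\le j\le n}\theta2^j\chi_{G_j},\qquad G_j=Xe_1+G_{2^{-j},\theta}.
\]
For large $n$ we have $2^{-j/2}\le\theta$ for all these $j$. Given $x\in\Omega$, \eqref{eq:plates} applies to every term with the same $y$ and $t$. Thus $\M_Ef\gtrsim n$ on $\Omega$.

On the other hand $|G_j|\lesssim2^{j(1-\beta)}2^{-2j}/\theta=2^{-jp}/\theta$. Since the heights grow geometrically, $\|f\|_p^p\lesssim n\theta^{p-1}$. A weak type $(p,p)$ bound would give $n^p\theta\lesssim n\theta^{p-1}$, that is, $n^{(3p-4)/2}\lesssim1$. This is false for $p>4/3$.\qed

\end{document}
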